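# SMOOTH SUPERPOSITIONS AND THE GENERAL EQUATION

Claude

*Autonomous unpublished manuscript*

*ABSTRACT. If $n\ge 5\cdot 2^{12D}$, a root of the general equation of degree $n$ cannot be built from arithmetic operations and smooth functions of one variable nested $D$ deep, on any open set and with any number of terms.*

## Introduction

Hilbert's thirteenth problem asks how far the roots of
$$f(Y)=Y^n+x_1Y^{n-1}+\dots+x_n$$
can be expressed by functions of few variables. With continuous functions, one variable and addition suffice, and Kolmogorov's formula [K57] nests them only twice. For smooth or analytic functions there are the obstructions of Ostrowski and Vitushkin (see [V04]), but these rest on differential transcendence or on counting, and do not reach the roots of $f$. For algebraic functions of one variable, Khovanskii [Kh70] found an obstruction when division is forbidden. When division is allowed, it is open whether they solve every equation ([Kh19], [RS26]).

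We treat the one-variable problem at each fixed depth, for arbitrary smooth functions. On an open subset of $\mathbf R^n$, the functions of *depth $0$* are the rational functions without poles. A function has *depth at most $D$* if it is a rational expression, with nonvanishing denominator, in functions of depth at most $D-1$ and finitely many functions
$$\varphi_1(u_1),\dots,\varphi_s(u_s),$$
where the $u_l$ are real of depth at most $D-1$ and the $\varphi_l$ are $C^\infty$. The number $s$ is not bounded. The main difficulty is that the $\varphi_l(u_l)$ may be tied by functional equations, as exponentials, abelian functions and polylogarithms are.

**THEOREM.** *If $n\ge5\cdot2^{12D}$, no root of $f$ has depth at most $D$ on a nonempty open set. The same holds on open subsets of $\mathbf C^n$ with holomorphic $\varphi_l$.*

The obstruction is wild ramification in residue characteristic $2$. To apply it, we construct a valuation for which every field of functions of one variable detects at most five stages of the ramification. Functional equations are traced back to commutative algebraic groups, in the manner of Ax [A72] and Kolchin [K73]. Valuations on subvarieties of these groups are then found with the degree formula of Gubler and Stadlöder [GS22]. For tori, a related use of tropical transversality appears in [G23].

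The theorem falls short of Hilbert's problem in two respects: $n$ grows with $D$, and auxiliary functions of two variables are not allowed. In particular it does not show that some resolvent degree exceeds $1$.

## 1 A chain of wildly ramified valuations

Throughout, $k$ is a countable algebraically closed subfield of $\mathbf C$. For a field $E$, write $\overline E$ for its algebraic closure, $\mathrm{Gal}(E)$ for its absolute Galois group and $E^{\rm sol}$ for its maximal prosolvable extension. For a profinite group $H$, let $H^\infty$ be the kernel of its maximal prosolvable quotient. This subgroup is perfect, and its formation commutes with surjections.

For a valuation $w$, write $wE$ for the value group and $Ew$ for the residue field. Elements of a valued extension are *independent over $E$* if they split into two families: the first has values linearly independent modulo $w\overline E$, and the second consists of units whose residues are algebraically independent over $Ew$. Such elements are algebraically independent, and the value of a polynomial in them is the least value of its terms. We also use that inertia groups are prosolvable. See [EP05] for these facts.

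### 1.1 *Construction of the chain*

Fix $r$ with $n\ge5\cdot2^r$ and put $n_i=\lfloor n/2^i\rfloor$. For $i=r,\dots,0$ we construct a rational function field $\kappa_i$ over $\overline{\mathbf F}_2$ and a monic $f_i\in\kappa_i[Y]$ of degree $n_i$ whose coefficients are among the variables. Its Galois group is thus $S_{n_i}$.

Start with the general polynomial $f_r$. If $f_{i+1}$ has roots $z_1,\dots,z_m$, consider over $\kappa_{i+1}((s))$ the separable polynomial
$$Y^{n_i-2m}\prod_{j=1}^m\,(Y^2+Y+z_j/s).$$
Every nonempty sum of the $z_j/s$ has a simple pole. So the inertia group is $\mathbf F_2^m$, and the Galois group permutes its coordinates as it permutes the $z_j$. By Krasner's lemma the same holds for every nearby monic polynomial. Choose such an $f_i$ with coefficients algebraically independent over $\kappa_{i+1}(s)$, and let $\kappa_i$ be the field they generate over $\kappa_{i+1}(s)$. Its $s$-adic valuation has residue field $\kappa_{i+1}$.

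Embed $k$ in $\overline{\mathbf Q}_2$. Let $K=k(x_1,\dots,x_{n'})$, where $n'=\operatorname{trdeg}\kappa_0\ge n$, with the Gauss valuation $v_0$. Identify $Kv_0$ with $\kappa_0$ so that $f$ reduces to $f_0$. Composition gives valuations $v_0,v_1,\dots,v_r=w$ with residue fields $\kappa_i$. Extend $w$ to $\overline K$, let $\Delta_i$ be the kernel of $w\overline K\to v_i\overline K$, and put $\Delta=\Delta_0$.

An extension of $w$ to an algebraically closed field is *admissible* if $\Delta$ is the set of all values that are infinitesimal with respect to $w(2)$. Then $v_i$ extends as $w$ modulo $\Delta_i$. For an algebraically closed subfield $F\supset k$, put
$$j(F)=\dim_{\mathbf Q}(wF\cap\Delta).$$

### 1.2 *The lower bound*

**PROPOSITION 1.1.** *Let $\Omega$ carry an admissible valuation, and let $t$ be a transcendence basis of $\Omega/K$ independent over $\overline K$. Let $K(t)=R_0\subset\dots\subset R_q\subset\Omega$, where $R_{p+1}$ is the solvable closure of the compositum of $R_p$ with fields $\overline F$ such that $k\subset F\subset R_p$ and $j(\overline F)\le5$. If $6q\le r$, then $f$ has no root in $R_q$.*

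PROOF: For $K(t)\subset E\subset\Omega$, let $G_i(E)$ be the Galois group of $f_i$ over $Ev_i$. Let $I_i(E)\subset\mathbf F_2^{n_{i+1}}$ be the image in it of the inertia group of $v_{i+1}$, and let $M_i$ be the group of vectors with sum zero. Consider the property
$$(P_s)\qquad G_i(E)\supset A_{n_i}\ \text{ for } i\le s,\qquad I_i(E)\supset M_i\ \text{ for } i<s.$$
Since $t$ is independent, the decomposition and inertia groups of $K(t)$ map onto those of $K$. So $R_0$ satisfies $(P_r)$.

*a) Let $E'/E$ be Galois. If $E$ satisfies $(P_s)$ and $G_s(E')\ne1$, then $E'$ satisfies $(P_s)$.*

Each $G_i(E')$ is normal in $G_i(E)$, so it contains $A_{n_i}$ as soon as it is nontrivial. At $v_{i+1}$, the commutator of an inertia element over $E$ with a decomposition element over $E'$ is an inertia element over $E'$. So if $G_{i+1}(E')\supset A_{n_{i+1}}$, then
$$I_i(E')\supset[M_i,A_{n_{i+1}}]=M_i,$$
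and $G_i(E')\neq1$. Descending induction proves a). In particular $E^{\rm sol}$ satisfies $(P_s)$.

*b) Let $E$ satisfy $(P_s)$, with $s\ge1$. Let $E'$ be obtained by adjoining fields $\overline F$, with $F\subset E$, on which $v_{s-1}$ and $v_s$ have the same valuation ring. Then $E'$ satisfies $(P_{s-1})$.*

In the decomposition group of $v_{s-1}$ over $E$, let $H$ be the normal subgroup acting trivially on all the residue fields $\overline Fv_{s-1}$. By hypothesis $H$ contains the inertia group of $v_s$. Its image in $G_{s-1}(E)$ therefore contains $M_{s-1}$, hence $A_{n_{s-1}}$, and so does the image of $H^\infty$. But $H$ acts on each $\overline F$ through an inertia group, so $H^\infty$ fixes $E'$. Apply a).

*c) Conclusion.* If $v_{i-1}$ and $v_i$ differ on $\overline F$, then $w\overline F$ meets $\Delta_{i-1}\setminus\Delta_i$. When $j(\overline F)\le5$ this happens for at most five indices, so it fails for one of $s,s-1,\dots,s-5$. Sort the fields by this index and apply b) six times. If $R_p$ satisfies $(P_s)$, then $R_{p+1}$ satisfies $(P_{s-6})$. Hence $R_q$ satisfies $(P_0)$, and $f_0$ has no root in $R_qv_0$. ◇

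## 2 Fields of one variable

Let $\mathcal U\supset K$ be a countable algebraically closed field with commuting derivations $\partial_a$ extending the $\partial/\partial x_a$, and with constants $k$. We assume that $\mathcal U$ is a directed union of differential subfields of finite transcendence degree, and that every integrable linear differential system over $\mathcal U$ has a full set of solutions in $\mathcal U$. Section 5 reduces the theorem to this setting. Differential subfields are always taken to contain $K$.

### 2.1 *Contact forms*

For $u\notin k$, let $U(u)$ be the field of elements whose gradient is proportional to that of $u$. We call such a field *univariate*. It is the field of constants of the derivations
$$X_{ab}=(\partial_au)\partial_b-(\partial_bu)\partial_a.$$
It is algebraically closed and stable under $d/du$, and it equals $U(z)$ for each of its nonconstant elements $z$.

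A field stable under a set of derivations is linearly disjoint from their constants, over its own constants. This has two consequences.

- **(L1)** A differential subfield $E$ containing $u$ is linearly disjoint from $U(u)$ over $E\cap U(u)$. In particular $\overline E\cap U(u)=\overline{E\cap U(u)}$.
- **(L2)** Distinct univariate fields $U(u)$ and $U(z)$ are linearly disjoint over $k$. Here one uses $X/X(z)$ for an $X=X_{ab}$ with $X(z)\ne0$.

For a subfield $\Phi\supset k$, let $\langle\Phi\rangle$ be the $\mathcal U$-span of $d\Phi$ in $\Omega_{\mathcal U/k}$. Let $\mathcal N$ be the space of *contact forms*, those vanishing on all the $\partial_a$. The Lie derivatives $L_a$ define an integrable connection on $\mathcal N$. If $W$ is the $k$-space of its horizontal elements, our assumptions give $\mathcal N=\mathcal U\otimes_kW$. Cartan's formula gives $dW\subset\Lambda^2W$.

Put $W_\Phi=W\cap\langle\Phi\rangle$. It spans $\mathcal N\cap\langle\Phi\rangle$ whenever that space is stable under the $L_a$. This holds for a differential subfield $E$, and then $W/W_E$ is the space of horizontal elements of $\Omega_{\mathcal U/E}$. It also holds for a subfield of $U=U(u)$ containing $u$ and stable under $d/du$, since
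$$L_a(dy-y'du)=(\partial_au)(dy'-y''du)\qquad(y\in U).$$
The same formula shows that the coefficients of an element of $W_U$, in a basis of such forms, are killed by the $X_{ab}$. So $W_U\subset\Omega_{U/k}$.

Call a differential subfield $E$ *saturated* if $W_E\subset\Omega_{E/k}$. The field $K$ is saturated. If $E$ is saturated and contains $u$, then $\overline E$ and $E\cdot U(u)$ are saturated.

**LEMMA 2.1.** *Let $E$ be saturated and let $U\ne V$ be univariate. Every $\theta\in W_V\cap(W_E+W_U)$ is closed in $\Omega_{\mathcal U/E}$.*

PROOF: We have $d\theta\in\Lambda^2W_V\cap(\Lambda^2W_E+\Lambda^2W_U)$. Contract it with a linear form vanishing on $W_E$. The result lies in $W_V\cap W_U$, which is zero by (L2). So $d\theta\in\Lambda^2W_E$. ◇

### 2.2 *Commutative groups*

From now on algebraic groups are commutative and connected, and $\mathrm{Inv}(G)$ is the space of invariant $1$-forms. A tuple of invariant forms is *faithful* if it vanishes on no subgroup of positive dimension.

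Let $C_0\subset C$ be algebraically closed of characteristic zero, and let $G$ be defined over $C_0$. A point of $G$ over an extension of $C$ is *generating* if its locus over $C$ lies in no coset of a proper $C_0$-subgroup. An invariant form that vanishes on an irreducible subvariety vanishes on the subgroup generated by its differences. The largest connected subgroup on which a form over $C_0$ vanishes is defined over $C_0$. So pull-back by a generating point is injective on $\mathrm{Inv}(G)$.

By [FW84], every finite tuple of closed forms in $\Omega_{\Phi/C}$ is $b^*\omega$ for a group $G$ over $C$, a point $b\in G(\Phi)$ and a tuple $\omega$ of invariant forms. After a quotient, a translation and passage to a subgroup, $\omega$ is faithful and $b$ is generating.

**LEMMA 2.2.** *Let $(G_1,\omega_1)$ and $(G_2,\omega_2)$ be defined over $C_0$, with $\omega_2$ faithful. Let $a,b$ be points over an extension of $C$, with $a$ generating and $a^*\omega_1=b^*\omega_2$ as forms over $C$. There are $m\ge1$ and $\lambda:G_1\to G_2$ over $C_0$ such that*
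$$\lambda^*\omega_2=m\omega_1,\qquad mb-\lambda a\in G_2(C).$$

PROOF: Let $H\subset G_1\times G_2$ be the largest connected subgroup on which $\omega_1-\omega_2$ vanishes. It is defined over $C_0$, and the locus of $(a,b)$ lies in one of its cosets. The hypotheses make $H\to G_1$ an isogeny. Invert it up to multiplication by $m$. ◇

### 2.3 *Abelian steps*

**DEFINITION 2.3.** An inclusion $E\subset E'$ of algebraically closed differential subfields is an *abelian step* if:

i) $E'=\overline{EU'}$, where $U=U(u)$ with $u\in E$, $B=U\cap E$, and $U'$ is an algebraically closed field between $B$ and $U$, stable under $d/du$ and of finite transcendence degree over $B$;

ii) for every univariate $V\ne U$, the elements of $W_V\cap W_{E'}$ are closed in $\Omega_{\mathcal U/E}$.

We carry along the following property, which holds for $\overline K$ and passes to increasing unions:
$$(C)\qquad W_V\cap W_E=W_{V\cap E}\quad\text{for every univariate }V.$$
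By (L1) it is automatic when $V\cap E\ne k$. For $g\in G(U(z))$, let $\ell_z(g)\in\operatorname{Lie}G\otimes U(z)$ be the logarithmic derivative with respect to $z$.

**PROPOSITION 2.4.** *Let $E\subset E'$ be an abelian step, where $E$ satisfies $(C)$. Then $E'$ satisfies $(C)$.*

*Let $V\neq U$ be univariate, with $F_0=V\cap E$ different from $F=V\cap E'$. Put $\varepsilon=1$ if $F_0=k$ and $\varepsilon=0$ otherwise, and put $e=\operatorname{trdeg}(F/F_0)-\varepsilon$. There are a group $G$ over $k$, points $g\in G(F)$ and $h\in G(U')$, and a faithful subspace $N_V\subset\mathrm{Inv}(G)$ of dimension $e$, such that:*

*i) $g-h\in G(E)$, and $h^*$ embeds $N_V$ in the horizontal forms of $\Omega_{U'/B}$;*

*ii) $\dim G\le e+\varepsilon$;*

*iii) if $\varepsilon=0$, then $F=\overline{F_0(g)}$ and $\ell_z(g)\in\operatorname{Lie}G\otimes F_0$ for nonconstant $z\in F_0$.*

PROOF: We use the following remark. If $\Phi\supset C$ is algebraically closed, a closed form of $\Omega_{\mathcal U/C}$ in the span of $d\Phi$ belongs to $\Omega_{\Phi/C}$. Indeed, in a transcendence basis of $\Phi$, its coefficients have differentials in that span.

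*a) Property $(C)$.* Suppose $V\cap E'=k$, and let $\theta\in W_V\cap W_{E'}$. The space $W_V$ embeds in $W/W_E$ and $d\theta\in\Lambda^2W_V$, so $d\theta=0$. Hence $\theta$ lies in $\Omega_{E'/k}$ as well as in $\Omega_{V/k}$. Represent it by a point $a$ over $E'$ and by a point $b$ over $V$. Lemma 2.2 shows that a multiple of $b$ is defined over $V\cap E'=k$. So $\theta=0$.

*b) Construction of $G$.* The space $W_F/W_{F_0}$ has dimension $e$ and embeds in $W_{E'}/W_E=W_{U'}/W_B$. So $e$ is finite. Choose a tuple $\theta$ in $W_F$ representing a basis, and a tuple $\theta'$ in $W_{U'}$ congruent to it modulo $W_E$.

Both tuples are closed over $E$. Since $W_V/W_{F_0}$ and $W_U/W_B$ embed in $W/W_E$, they are closed over $F_0$ and $B$ respectively. They therefore lie in $\Omega_{F/F_0}$ and $\Omega_{U'/B}$. Write $\theta'=a^*\omega_1$ with $G_1$ over $B$, and $\theta=b^*\omega_2$ with $G_2$ over $F_0$, the forms being faithful and the points generating. By (L1), $a$ is still generating over $E$.

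If $\varepsilon=1$, then $G_2$ is defined over $k$. If $\varepsilon=0$, then $b$ too is generating over $E$, and Lemma 2.2 gives an isogeny $G_1\to G_2$ over $\overline{BF_0}$ matching the forms up to an integer factor. By (L2) we can specialize the finitely many coefficients from $B$ to $k$ while fixing $F_0$. After an isogeny we may thus assume, in both cases, that $(G_2,\omega_2)$ is defined over $k$.

Apply Lemma 2.2 with $C_0=B$ and $C=E$. Put $G=G_2$, $g=mb$, $h=\lambda a$, and let $N_V$ be the span of $\omega_2$. This gives i).

*c) The dimension of $G$.* Take $z\in F$ nonconstant, in $F_0$ if $\varepsilon=0$. Choose $X=X_{ab}$, formed with $u$, such that $X(z)\ne0$. It preserves $E$ and kills $U$, so i) gives
$$X(z)\,\ell_z(g)\in\operatorname{Lie}G\otimes E.$$
If $\varepsilon=0$, then $\ell_z(g)$ has coefficients in $F_0$. All forms $g^*\omega$ are then horizontal over $E$, so $\mathrm{Inv}(G)$ embeds in $W_F/W_{F_0}$. This gives ii) and iii).

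If $\varepsilon=1$, the ratios of the coefficients of $\ell_z(g)$ lie in $F\cap E=k$. The forms in $\mathrm{Inv}(G)$ killing $\ell_z(g)$ thus have codimension at most one. They pull back injectively to closed contact forms, which lie in $W_F$. This gives ii). ◇

## 3 Generic valuations

In this section $E$ is a countable algebraically closed field with an admissible valuation $w$. Groups and their homomorphisms are defined over $k$.

### 3.1 *Abelian varieties*

Over a complete algebraically closed field with a nontrivial real valuation, an abelian variety $A$ is the analytic quotient, by a lattice, of a toric extension of an abelian variety with good reduction $\tilde A$. A point of this extension has a tropicalization in a real vector space and a reduction in $\tilde A$. Both are additive and functorial. A class $L\in NS(A)$ determines, linearly and functorially, a quadratic form $q_L$ on that vector space and a class $\tilde L\in NS(\tilde A)$.

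Taking total masses in the description of canonical measures in [GS22] gives the following. For a subvariety $X\subset A$ of dimension $d$, there are finitely many rational polytopes $\sigma_\alpha$, subvarieties $Y_\alpha\subset\tilde A$ with $\dim\sigma_\alpha+\dim Y_\alpha=d$, and constants $c_\alpha>0$, such that
$$L^d\cdot X=\sum_\alpha c_\alpha\det(q_L|_{\sigma_\alpha})\,(\tilde L^{\dim Y_\alpha}\cdot Y_\alpha).\tag{1}$$
Moreover, each interior point of $\sigma_\alpha$ is the tropicalization of a lift of a point of $X^{\rm an}$ whose reduction is the generic point of $Y_\alpha$. The indices are the non-degenerate strata of a polystable alteration. The formula holds for ample $L$, hence for all $L$.

**LEMMA 3.1.** *Let $A$ be an abelian variety, and let $Y\subset A_E$ have dimension $b$ and generic point $\xi$. Suppose that $N\subset\mathrm{Inv}(A)$ has dimension $b$ and spans $\Omega_{E(\xi)/E}$. Then $w$ has an admissible extension to $\overline{E(\xi)}$ with the following property. For every homomorphism of abelian varieties $\pi:A\to A'$ and every $a\in A'(E)$, the field $\overline{k(a+\pi\xi)}$ contains*
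$$n_\pi=\dim\,(N\cap\pi^*\mathrm{Inv}(A'))$$
*elements independent over $E$.*

PROOF: *a) Candidates.* The valuation $w$ is composed of a valuation $w_1$ trivial on $k$, a real valuation $w_2$ with residue characteristic $2$, and a valuation $w_3$ trivial on $\overline{\mathbf F}_2$. Specialize the cycle $X=Y\times Y\subset A^2$ by $w_1$. Apply (1) to each component over the completion of $Ew_1$, and specialize the resulting $Y_\alpha$ by $w_3$. Specialization preserves degrees, so we get a formula (1) for $X$ with the $Y_\alpha$ defined over $Ew$. Let $\rho_\alpha(\pi)$ be the sum of the dimensions of the images of $\sigma_\alpha$ and $Y_\alpha$ under $\pi\circ\mathrm{pr}_1$.

Each $\alpha$ gives an extension of $w$ to $\overline{E(X)}$. At the first and third stages take a valuation centred at the generic point of the chosen component. At the second take a point of $\sigma_\alpha$ whose coordinates have the largest possible rational rank modulo the countable value group. The new values and residues account for the whole transcendence degree, so no other values appear and the extension is admissible. Restrict it to the first factor.

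Put $F=\overline{k(a+\pi\xi)}$. The tropicalization of the $w_1$-reduction of $a+\pi\xi$ has coordinates in $w_2(Fw_1)$, and its final reduction is defined over $Fw$. Translation by $a$ changes these only by values and residues of $E$. So $F$ contains $\rho_\alpha(\pi)$ elements independent over $E$.

*b) Choice of a candidate.* Suppose that every $\alpha$ admits a $\pi_\alpha$ with $\rho_\alpha(\pi_\alpha)<n_{\pi_\alpha}$. Embed $E$ in $\mathbf C$ over $k$, and put $R=\operatorname{End}(A)\otimes\mathbf Q$. The reductive group $R^\times$ acts on $H=H_{2b}(A(\mathbf C),\mathbf R)$, and by right translation on the space $\mathcal P$ of real homogeneous polynomials of degree $2b$ on $R$.

For each $\pi$, choose an idempotent $e_\pi\in R$ with the same kernel up to isogeny, and put $\lambda_\pi(t)=1+(t-1)e_\pi$. Let $H^{<\pi}$ and $\mathcal P^{<\pi}$ be the sums of the weight spaces of $\lambda_\pi$ of weight less than $2n_\pi$.

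A polarization gives a Poincaré class $\wp$ on $A^2$ and a pairing on $H=\Lambda^{2b}H_1$ that is definite on Hodge classes. Up to a nonzero constant,
$$\Psi(\phi):=\langle\phi_*[Y],[Y]\rangle=\big((\phi\times1)^*\wp\big)^{2b}\cdot X\qquad(\phi\in R).$$
Formula (1) writes $\Psi=\sum\Psi_\alpha$. The polynomial $\Psi_\alpha(\phi\lambda_\pi(t))$ has degree at most $2\rho_\alpha(\pi)$ in $t$. Indeed, the determinant has degree at most twice the dimension of the image of $\sigma_\alpha$. For the other factor, an $\ell$-adic class pulled back by $\pi\circ\mathrm{pr}_1$ vanishes on $Y_\alpha$ when its degree exceeds twice the dimension of the image. Hence $\Psi\in\sum_\alpha\mathcal P^{<\pi_\alpha}$.

By definiteness, the equivariant map $x\mapsto(\phi\mapsto\langle\phi_*x,[Y]\rangle)$ is injective on the subrepresentation generated by $[Y]$. An equivariant retraction preserves weights, so $[Y]\in\sum_\alpha H^{<\pi_\alpha}$.

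Let $\omega$ generate $\Lambda^bN$. For every $\pi$, the class $\omega\wedge\bar\omega$ is divisible by a class of degree $2n_\pi$ pulled back by $\pi$, so it vanishes on $H^{<\pi}$. Thus $\int_Y\omega\wedge\bar\omega=0$. This contradicts $\omega|_Y\ne0$. ◇

### 3.2 *Arbitrary commutative groups*

Let $\Gamma$ be an extension of an abelian variety $A$ by the product of a torus $\Gamma_m$ and a vector group $\Gamma_a$. Every real combination of the functions $\log|\chi|$ on $\Gamma_m$ extends uniquely to a continuous homomorphism $l:\Gamma(\mathbf C)\to\mathbf R$ trivial on $\Gamma_a$. Every linear form on $\Gamma_a$ extends uniquely to a continuous homomorphism $v:\Gamma(\mathbf C)\to\mathbf C$ trivial on $\Gamma_m$. The $(1,0)$-forms $\partial l$, $\partial v$ and $\partial\bar v$ are invariant, and $\partial\bar v$ comes from $A$.

For $N\subset\mathrm{Inv}(\Gamma)$, put
$$N_m=\{l:\partial l\in N_{\mathbf C}\},\qquad N_a=\{v:\partial v,\ \partial\bar v\in N_{\mathbf C}\},\qquad N_A=N\cap\mathrm{Inv}(A).$$
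We assume from now on:

$(*)$ *for all $\Gamma$ and $N$ over $k$, the space $N_a$ is defined over $k$.*

A countable iteration shows that every countable subfield of $\mathbf C$ lies in such a $k$.

**PROPOSITION 3.2.** *Let $\xi$ be a point of $\Gamma$ over an extension of $E$. Suppose that a basis of $N$ stays linearly independent in $\Omega_{E(\xi)/E}$. Then $w$ has an admissible extension to $\overline{E(\xi)}$ such that:*

*i) $\overline{k(\xi)}$ contains a transcendence basis of $\overline{E(\xi)}/E$ independent over $E$;*

*ii) for every $\pi:\Gamma\to G$ and $a\in G(E)$, the field $\overline{k(a+\pi\xi)}$ contains at least $\dim\pi(\Gamma)-5\delta$ elements independent over $E$, where $\delta$ is the codimension of $N\cap\pi^*\mathrm{Inv}(G)$ in $\pi^*\mathrm{Inv}(G)$.*

PROOF: Let $p,c,b$ be the dimensions of $N_m$ (real), $N_a$ and $N_A$. The corresponding $p+c+b$ forms lie in $N_{\mathbf C}$ and are independent.

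*a) Slicing.* Complete these forms to a basis by differentials of functions $s\in k(\xi)$. Give the $s$ the Gauss valuation and replace $E$ by $\overline{E(s)}$, embedded in $\mathbf C$ with general values of $s$. The locus $Z$ of $\xi$ now has dimension $p+c+b$, and the forms are generically a basis on it.

Divide $\Gamma$ by the annihilator of $N_a$ in $\Gamma_a$; this map is generically finite on $Z$. Compactify the quotient as a bundle over $A$ with fibre $X_\Sigma\times\mathbf P^c$, for a smooth projective fan $\Sigma$. Let $\overline Z$ be the closure of the image of $Z$.

Take $\Sigma$ so fine that $\overline Z$ meets all toric strata properly, for $\Sigma$ and its refinements. As for tropical compactifications [T07], it suffices to take a normal crossing compactification of a model of $Z$ over the $\mathbf P^c$-bundle, and to make the image of each of its cones a union of cones of $\Sigma$.

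A basis of $N_a$ extends to a $C^\infty$ map $v$ from the bundle to $\mathbf P^c$. Let $\beta$ be the pull-back of the Fubini–Study form, let $\omega$ generate $\Lambda^bN_A$, and put
$$\eta=\beta^c\wedge i^{b^2}\omega\wedge\bar\omega.$$
Wedge product with $\omega\wedge\bar\omega$ kills $\partial\bar v$ and $\bar\partial v$. So $\eta$ is closed and semipositive. On $\Gamma$ it is a positive multiple of $|\partial v_1\wedge\dots\wedge\partial v_c\wedge\omega|^2$.

*b) The torus.* For a cone $\sigma$ of dimension $p$, let $\mu(\sigma)\ge0$ be the integral of $\eta$ over the intersection cycle of $\overline Z$ with the stratum of $\sigma$. The divisor of a character is cohomologically trivial, since its class comes from $\operatorname{Pic}^0A$. So $\mu$ is a Minkowski weight [FS97], and it is compatible with refinement because the intersections are proper.

For a $p$-tuple $\chi$ of characters, with associated map $l_\chi$ to $\mathbf R^p$, put
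$$d(\chi)=\int_{\overline Z}\psi(l_\chi)\bigwedge_i(dl_{\chi_i}\wedge d^cl_{\chi_i})\wedge\eta,$$
where $\psi$ is a product of smooth compactly supported probability densities. On a refinement of $\Sigma$, the form in front of $\eta$ represents, suitably normalized, the pull-back of the point class of $(\mathbf P^1)^p$. So $d(\chi)$ does not depend on $\psi$, and it is the degree of the push-forward of $\mu$ by $\chi$. The push-forward formula ([FS97], [ST08]) gives
$$d(\chi)\le\sum_\sigma\mu(\sigma)\,|\det(\chi|_\sigma)|.$$

Choose tuples $\chi$ and integers $q$ such that $l_\chi/q$ tends to a basis $l$ of $N_m$, and use the densities $q^{-p}\psi(\cdot/q)$. The limiting integrand is nonzero for suitable $\psi$, so Fatou's lemma gives $\liminf d(\chi)/q^p>0$. Hence some $\sigma$ has $\mu(\sigma)>0$ and $\det(l|_\sigma)\ne0$.

Let $Z_\sigma$ be a component of the corresponding intersection with $\int_{Z_\sigma}\eta>0$. Intersect successively with the $p$ toric divisors through $Z_\sigma$, and compose divisorial valuations along this flag. We get a valuation trivial on $E$ and centred at $Z_\sigma$, for which a character has value zero exactly when it vanishes on $\sigma$.

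*c) The vector group and the abelian quotient.* Suppose $c>0$. Since $\eta$ vanishes on the divisor at infinity of the $\mathbf P^c$-bundle, $Z_\sigma$ is not contained in it. That divisor has class $\beta$. So $\beta^{c-1}\wedge\omega\wedge\bar\omega$ is nonzero on some component of its intersection with $Z_\sigma$. Compose with a divisorial valuation centred at this component. The homogeneous coordinates at infinity then give $c-1$ residues $y_i$ algebraically independent over $E$. If $c=0$, omit this step.

Call the resulting valuation $\nu$, and let $\xi_A$ be the $\nu$-reduction of the image of $\xi$ in $A$. Its locus over $\overline{E(y)}$ has dimension $b$, and $\omega$ is nonzero on it. Give the $y_i$ the Gauss valuation, apply Lemma 3.1 over $\overline{E(y)}$, and compose with $\nu$. The result is admissible.

*d) Counting.* Write $\xi$ as the sum of a $\nu$-integral point and a point $\xi'$ of $\Gamma_m\times\Gamma_a$. Then $a+\pi\xi$ is the sum of a $\nu$-integral point and $\pi\xi'$. Use a local trivialization of $G$ over its abelian quotient, defined over $k$. In it, the toric coordinates of $a+\pi\xi$ differ from those of $\pi\xi'$ by $\nu$-units, and the additive coordinates differ by $\nu$-integers.

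Let $p',c',b'$ be the dimensions of the parts of $N_m,N_a,N_A$ that come from $G$. The field $\overline{k(a+\pi\xi)}$ contains:

- $p'$ independent toric values, since $\det(l|_\sigma)\neq0$;
- if $c'>0$, one further value, that of the pole, and $c'-1$ independent residues from ratios of additive coordinates;
- $b'$ further elements, whose $\nu$-residues are independent over $\overline{E(y)}$, by Lemma 3.1.

For $\pi=\mathrm{id}$ these elements, together with the $s$, give i). In general, the three spaces pulled back from $G$ have total dimension $\dim\pi(\Gamma)$. Membership in $N_m$, $N_a$ and $N_A$ imposes on them at most $2\delta$, $2\delta$ and $\delta$ conditions. This gives ii). ◇

### 3.3 *Extension along an abelian step*

Call an admissible valuation on a subfield $E\subset\mathcal U$ *good* if $j(V\cap E)\le5$ for every univariate $V$. This property passes to increasing unions. It holds for $\overline K$, where $V\cap\overline K$ has transcendence degree at most one.

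**PROPOSITION 3.3.** *Let $E\subset E'$ be an abelian step, where $E$ satisfies $(C)$. A good valuation on $E$ extends to a good valuation on $E'$ for which $U'/B$ has a transcendence basis independent over $E$.*

*If $U'=\overline{B(g_0)}$, where $g_0$ is a generic point of a group over $k$ and $\ell_u(g_0)$ has coefficients in $B$, the basis can be taken in $\overline{k(g_0)}$.*

PROOF: Consider pairs $(\Gamma,\xi)$, with $\Gamma$ over $k$ and $\xi\in\Gamma(U')$ generating over $B$. Let $N\subset\mathrm{Inv}(\Gamma)$ consist of the forms whose pull-back to $\Omega_{U'/B}$ is horizontal. Horizontal forms independent over $k$ are independent over $\mathcal U$, so $\dim N$ is bounded. Choose a pair with $\dim N$ maximal. Taking products shows that $\xi^*N$ contains every horizontal form pulled back from a group over $k$. In the special case of the statement, take $\xi=g_0$.

Apply Proposition 3.2, and give the Gauss valuation to any remaining transcendence generators of $U'$. Then $wU'\cap wE=wB$, so $j(U')=j(B)$.

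For $V\ne U$ with $F\neq F_0$, use the notation of Proposition 2.4. By Lemma 2.2, a multiple of $g$ equals $a+\pi\xi$, with $a\in G(E)$ and with $\pi^*$ embedding $N_V$ in $N$. Put $e'=\dim\pi(\Gamma)$. Then $e\le e'\le e+\varepsilon$ and $\delta\le e'-e$. The field $F$ contains at least $e'-5\delta$ elements independent over $E$. Abhyankar's inequality for $F/F_0$ gives
$$j(F)-j(F_0)\le\dim_{\mathbf Q}\frac{wF\cap wE}{wF_0}\le e+\varepsilon-e'+5\delta\le5\varepsilon.$$
If $\varepsilon=1$, then $j(F_0)=0$. So $j(F)\le5$ in both cases. ◇

## 4 One layer of a superposition

Let $E$ be a saturated differential subfield such that $\overline E$ satisfies $(C)$. Let $U_l=U(u_l)$, for $1\le l\le s$, be distinct univariate fields with $u_l\in E$. We isolate the part of the $U_l$ that carries all the algebraic relations among them.

### 4.1 *Adjoining primitives*

Call a group *simple* if it is $\mathbf G_a$, $\mathbf G_m$ or a simple abelian variety. A *primitive* over a differential field $T\supset E$ is a point $g\in G(U_l)$, for some $l$ and some simple $G$ over $k$, such that $\ell_{u_l}(g)$ has coefficients in $T$.

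If $g$ is algebraic over $T$, its conjugates differ from it by constants, so $T(g)/T$ is abelian. Otherwise $g$ is generating. The forms $g^*\omega$ are then horizontal and independent, so $g$ is generic in $G$. They are closed and span $W_{T(g)}/W_T$, so $\overline T\subset\overline{T(g)}$ is an abelian step.

Put
$$T_0=\Big(E\cdot\prod_l\overline{E\cap U_l}\Big)^{\rm sol},\qquad T_{m+1}=T_m(g_m)^{\rm sol},\qquad T=\bigcup_mT_m,$$
where $g_m$ is a primitive over $T_m$. Enumerate the $g_m$ so that $T$ contains all its primitives. Put $B_l=T\cap U_l$.

**LEMMA 4.1.** *The field $T$ is saturated.*

PROOF: We show by induction that $W_{T_m}\subset\Omega_{T/k}$. This holds for $m=0$. Let $g_m\in G(U_l)$, $u=u_l$ and $\omega\in\mathrm{Inv}(G)$. Put $y=\omega(\ell_u(g_m))$ and $\theta=g_m^*\omega-y\,du$. These forms $\theta$ span the new contact forms, and
$$L_a\theta=(\partial_au)(dy-y'du).$$
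Write $dy-y'du=\sum c_i\theta_i$ with independent $\theta_i\in W_{T_m}\cap W_{U_l}$. All these forms are defined over both $T$ and $U_l$, so $c_i\in B_l$. Antiderivatives $C_i$ of the $c_i$ with respect to $u$ exist in $U_l$ and are primitives over $T$, so they lie in $T$. The form $\theta-\sum C_i\theta_i$ is horizontal and defined over $T$. ◇

**LEMMA 4.2.** *The restriction map $\mathrm{Gal}(T)\to\prod_l\mathrm{Gal}(B_l)$ is surjective.*

PROOF: Each factor is a quotient of the perfect group $\mathrm{Gal}(T)$. A closed subgroup of a finite product of perfect groups that surjects onto every pair of factors is the whole product ([R76], Lemma 5.2.2). So it suffices to treat a pair $i\ne j$. We do this for each $T_m$ by induction. For $T_0$ the factors are trivial.

Write $S=T_m$, $g=g_m$ and $S_i=S\cap U_i$. We may assume that $g$ is generic in $G$. Put $F_i=U_i\cap\overline{S(g)}$. If $F_i\ne\overline{S_i}$, Proposition 2.4 and Lemma 2.2 give, after lifting through an isogeny, a point $g^{(i)}\in G(F_i)$ with
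$$F_i=\overline{S_i(g^{(i)})},\qquad a_i:=g^{(i)}-g\in G(\overline S).$$
If $g\in G(U_i)$, simply take $g^{(i)}=g$.

Let $L$ be a finite Galois extension of $S(g)$ contained in both $S(g)F_i$ and $S(g)F_j$. We show that it is abelian.

*a) The cover of $G_{\overline S}$ defined by $L\overline S$ is unramified.* Let $\mathcal D$ be a component of its branch divisor. Then $F_i\ne\overline{S_i}$ and $\mathcal D+a_i$ is defined over $\overline{S_i}$, and likewise for $j$. These two divisors are translates of one another. By (L2) we may specialize the coefficients of the second to $k$ while fixing the first. So both are translates of a divisor $\mathcal D_0$ over $k$.

Since $G$ is simple, $\mathcal D_0$ has finite stabilizer. Hence $\mathcal D+a_i=\mathcal D_0+b_i$ with $b_i\in G(\overline{S_i})$, likewise for $j$, and $g^{(i)}-b_i$ differs from $g^{(j)}-b_j$ by a torsion point. So $g^{(i)}-b_i$ is defined over $U_i\cap U_j=k$, which is absurd. Étale covers of $G$ are abelian, so $L\overline S/\overline S(g)$ is abelian.

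*b) We have $L\cap\overline S=S$.* The logarithmic derivatives of $a_i$ have coefficients in $S\overline{S_i}$. So $a_i$ is defined over the maximal abelian extension $R_i$ of $S\overline{S_i}$. By (L1),
$$L\cap\overline S\subset R_iF_i\cap\overline S=R_i.$$
The inclusion $L\cap\overline S\subset R_i$ also holds when $F_i=\overline{S_i}$. The same is true for $j$. By induction, $\mathrm{Gal}(S)$ is the product of its normal subgroups $\mathrm{Gal}(S\overline{S_i})$ and $\mathrm{Gal}(S\overline{S_j})$. Both have abelian image in $\mathrm{Gal}(L\cap\overline S/S)$. This group is therefore solvable, hence trivial.

So $L/S(g)$ is abelian. By Goursat's lemma, the image of $\mathrm{Gal}(S(g))$ in $H_i\times H_j$, where $H_i=\mathrm{Gal}(S(g)\cap U_i)$, contains $H_i^\infty\times H_j^\infty$. This product is then the image of $\mathrm{Gal}(S(g))^\infty$, which is the assertion for $T_{m+1}$. ◇

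### 4.2 *Independence*

Put $E_l=\overline{TU_1\cdots U_l}$, with $E_0=\overline T$. These fields are saturated. Exhaust $U_l$ by algebraically closed fields, stable under $d/du_l$ and of finite transcendence degree over $U_l\cap E_{l-1}$. By Lemma 2.1, $E_l$ is then the union of a sequence of abelian steps starting from $E_{l-1}$. In particular every $E_l$ satisfies $(C)$.

**LEMMA 4.3.** *For $i>l$, we have $U_i\cap E_l=\overline{B_i}$.*

PROOF: For $l=0$ this is (L1). Assume it up to $l-1$, and suppose it fails for $l$ and some $i>l$. Apply Proposition 2.4 to a sufficiently large step over $E_{l-1}$, and pass to a simple quotient of the group. We get $g\in G(U_i\cap E_l)$, not algebraic over $B_i$, and $h\in G(U_l)$, such that
$$g-h\in G(E_{l-1}),\qquad\ell_{u_i}(g)\in\operatorname{Lie}G\otimes\overline{B_i}.$$

Put $L=TU_1\cdots U_l$. By Lemma 4.2, every element of $\mathrm{Gal}(B_i)$ lifts to an element of $\mathrm{Gal}(T)$ fixing $\overline{B_1},\dots,\overline{B_l}$. By the induction hypothesis and (L1), this lift extends by the identity on $U_1,\dots,U_l$. Hence $L\cap\overline{B_i}=B_i$.

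Every $\tau\in\mathrm{Gal}(L)$ commutes with the derivations, fixes $h$ and preserves $E_{l-1}$. Therefore
$$\tau g-g\in G(U_i\cap E_{l-1})=G(\overline{B_i}).$$
The trace $g^\natural\in G(L\cap U_i)$ of $g$ thus differs from a positive multiple of $g$ by a point over $\overline{B_i}$. Its logarithmic derivative has coefficients in $L\cap\overline{B_i}=B_i$. So $g^\natural$ is a primitive over $T$, and it lies in $G(B_i)$. This makes $g$ algebraic over $B_i$, a contradiction. ◇

CONSEQUENCE: Apply Proposition 3.3 first along the $\overline{T_m}$ and then along the $E_l$. A good valuation on $\overline E$ extends to a good valuation on $\overline{EU_1\cdots U_s}$, with a transcendence basis $t$ independent over $\overline E$ such that:

i) each transcendental $g_m\in G(U_l)$ is algebraic over $k(t\cap U_l)$;

ii) each $U_l$ is algebraic over $B_l(t\cap U_l)$.

## 5 The general equation

**LEMMA 5.1.** *Let $\mathcal F$ be a field of characteristic zero with commuting derivations $\partial_a$. Suppose it is differentially generated, over a finitely generated differential field, by $y_1,\dots,y_q$. Suppose that the gradient of $y_i$ is proportional to the nonzero gradient of an element $u_i$ of the differential field generated at the previous stage. Then every finite set $S\subset\mathcal F$ lies in a finitely generated subfield carrying commuting derivations $\partial'_a$ that agree with the $\partial_a$ on $S$.*

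PROOF: We argue by induction on $q$. Write $\mathcal F=\mathcal F_0(y,y',y'',\dots)$, where $\mathcal F_0$ is the previous stage, $y=y_q$, and primes are derivatives with respect to $u=u_q$.

If the $y^{(i)}$ are algebraically independent over $\mathcal F_0$, choose $h$ with $S\subset\mathcal F_0(y,\dots,y^{(h-1)})$. Otherwise let $y^{(h)}$ be the first that is algebraic over $\mathcal F_0$ and its predecessors, so that $\mathcal F=\mathcal F_0(y,\dots,y^{(h)})$.

Apply the induction hypothesis to $u$, the coefficients of the elements of $S$, and those of the minimal equation of $y^{(h)}$ if there is one. Adjoin $y,\dots,y^{(h)}$ to the resulting field, and set
$$\partial'_ay^{(i)}=y^{(i+1)}\partial_au\qquad(i<h).$$
In the first case set $\partial'_ay^{(h)}=0$. In the second, the unique extension satisfies $\partial'_ay^{(h)}=\partial_ay^{(h)}$. In both cases the new gradients of the $y^{(i)}$ are proportional to that of $u$, so the commutators vanish on the generators. ◇

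PROOF OF THE THEOREM: Put $r=12D$, and suppose that a root of $f$ has depth at most $D$. Regard the formula as depending on $x_1,\dots,x_{n'}$, and take Taylor series at a point. A function $\varphi(u)$ has gradient proportional to that of $u$, and its series is constant if that of $u$ is.

Apply Lemma 5.1 to the constants, the variables and the functions $\varphi(u)$ occurring in the formula. The same algebraic identities and proportionalities then hold in a finitely generated differential field. Enlarge its constants to a field $k$ satisfying $(*)$. Adjoin Picard–Vessiot extensions and algebraic closures countably many times. This gives a field $\mathcal U$ as in Section 2.

Let $E^{(0)}=K$. Let $E^{(d)}$ be the compositum of $E^{(d-1)}$ with the fields $U(u)$, for the arguments $u$ of the $d$-th layer of the formula. These fields are saturated, and $f$ has a root in $E^{(D)}$.

By Section 4, the field $\Omega=\overline{E^{(D)}}$ has a good valuation. The union $t$ of the bases obtained for the $D$ layers is a transcendence basis independent over $\overline K$. We construct a tower as in Proposition 1.1, starting from $R_0=K(t)$, with $E^{(d)}\subset R_{2d}$.

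Suppose $E=E^{(d)}\subset R_{2d}$, and use the notation of Section 4 for the next layer. For $p=2d$ and $p=2d+1$, put
$$R_{p+1}=\Big(R_p\cdot\prod_l\overline{R_p\cap U_l}\Big)^{\rm sol}.$$
The adjoined fields lie in the $U_l$, so they have $j\le5$. The field $R_{2d+1}$ contains $T_0$ and, by i), every transcendental $g_m$. It is solvably closed, so it contains $T$, and hence every $B_l$. By ii), $R_{2d+2}$ contains every $U_l$, and so contains $E^{(d+1)}$.

Thus $f$ has a root in $R_{2D}$. Since $6\cdot2D=r$, this contradicts Proposition 1.1. The holomorphic case is identical. ◇

REMARKS 5.2:

i) Any formula for a root of $f$ in smooth functions of one variable has depth greater than $\frac1{12}\log_2(n/5)$. We have not tried to optimize the constant.

ii) Only the Taylor series at one point were used, so the theorem also holds for formal power series $\varphi_l$.

## Bibliography

[A72] Ax, J. — Some topics in differential algebraic geometry I, *Amer. J. Math.* **94** (1972), 1195–1204.

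[EP05] Engler, A. J., Prestel, A. — *Valued fields*, Springer, 2005.

[FS97] Fulton, W., Sturmfels, B. — Intersection theory on toric varieties, *Topology* **36** (1997), 335–353.

[FW84] Faltings, G., Wüstholz, G. — Einbettungen kommutativer algebraischer Gruppen und einige ihrer Eigenschaften, *J. reine angew. Math.* **354** (1984), 175–205.

[G23] Gallinaro, F. — Exponential sums equations and tropical geometry, *Selecta Math.* **29** (2023).

[GS22] Gubler, W., Stadlöder, S. — Monge–Ampère measures for toric metrics on abelian varieties, arXiv:2204.12179.

[K57] Kolmogorov, A. N. — On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition, *Dokl. Akad. Nauk SSSR* **114** (1957), 953–956.

[K73] Kolchin, E. R. — *Differential algebra and algebraic groups*, Academic Press, 1973.

[Kh70] Khovanskii, A. G. — The representability of algebroidal functions by superpositions of analytic functions and algebroidal functions of one variable, *Funct. Anal. Appl.* **4** (1970), 152–156.

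[Kh19] Khovanskii, A. G. — On representability of algebraic functions by radicals, arXiv:1903.08632.

[R76] Ribet, K. — Galois action on division points of abelian varieties with real multiplications, *Amer. J. Math.* **98** (1976), 751–804.

[RS26] Reichstein, Z., Scavia, F. — The resolvent degree of the general polynomial of degree $n$ is at most $n-\sqrt n$, arXiv:2612.01424.

[ST08] Sturmfels, B., Tevelev, J. — Elimination theory for tropical varieties, *Math. Res. Lett.* **15** (2008), 543–562.

[T07] Tevelev, J. — Compactifications of subvarieties of tori, *Amer. J. Math.* **129** (2007), 1087–1104.

[V04] Vitushkin, A. G. — On Hilbert's thirteenth problem and related questions, *Russian Math. Surveys* **59** (2004), 11–25.
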